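\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,stmaryrd}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Bl}{\widehat{\mathbb{C}}^2}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pt}{\partial_t}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Boundaries of anti-self-dual manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
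\begin{abstract}
Every closed oriented smooth Riemannian $3$-manifold is isometric to the boundary of a compact
anti-self-dual $4$-manifold. The filling can be prescribed up to connected sum with copies of $\CPb$.
\end{abstract}
\maketitle

\section{Introduction and statement}

A condition on the Weyl tensor $W=W^++W^-$ of a compact oriented $4$-manifold may restrict the metric of
its boundary $(M,h)$. The following is known about locally conformally flat metrics ($W=0$) and
anti-self-dual metrics ($W^+=0$).
\begin{itemize}
\item Moroianu \cite{mor} proved that if $(M,h)$ bounds a locally conformally flat manifold, then its eta
invariant is an integer, whatever the second fundamental form. This followed work of Chern and Simons
\cite{cs}, Atiyah, Patodi and Singer \cite{aps}, Long and Reid \cite{lr}, and Dai \cite{dai}.
\item LeBrun \cite{leb82} showed that a \emph{real-analytic} $(M,h)$ is an umbilic hypersurface in a germ of
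anti-self-dual manifold. He conjectured \cite{leb91} that, near the round metric on $S^3$, the germ extends over
the ball only for metrics ``of positive frequency'', a condition of infinite codimension. Biquard \cite{biq}
proved this, and also treated boundary data with a non-zero trace-free second fundamental form.
\item Fine, Lotay and Singer \cite{fls} found a similar frequency condition for hyperk\"ahler fillings.
Hitchin \cite{hit} and Gursky, McKeown and Tyrrell \cite{gmt} obtained obstructions to
self-dual Poincar\'e--Einstein fillings from the eta invariant.
\item Taubes \cite{tau} proved that for $X$ closed, $X\#N\CPb$ is anti-self-dual when $N$ is large.
Kovalev and Singer \cite[Theorem G]{ks} adapted this to manifolds with conformally flat cylindrical ends,
whose cross-sections have constant curvature.
\end{itemize}

We show that the equation $W^+=0$ imposes no restriction on the boundary metric, either local or global.
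Write $\alpha\odot\beta=\alpha\otimes\beta+\beta\otimes\alpha$. A $1$-form $\alpha$ on $M$ is a
\emph{negative contact form} if $\alpha\wedge d\alpha<0$ for the boundary orientation.

\begin{theorem}\label{main}
Let $X$ be a compact connected oriented $4$-manifold with non-empty boundary $M$, and let $h$ be any smooth
Riemannian metric on $M$. For every sufficiently large $N$, the manifold $X\#N\CPb$ carries an
anti-self-dual metric, smooth up to the boundary, which induces $h$ on $M$.

Moreover, given pointwise independent negative contact forms $\alpha,\beta$, one can require the second
fundamental form to lie in a prescribed $C^\infty$ neighborhood of $\alpha\odot\beta$.
\end{theorem}

Such forms always exist (Lemma \ref{contact}). The metric $h$ is attained exactly, and it need not be analytic
or close to any model. For non-analytic $h$, even the existence of an anti-self-dual collar appears to be new.
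The theorem becomes false if the boundary is required to be umbilic (Section \ref{conseq}).

The proof has two parts. At high frequency, a variation of $h$ has two essential polarizations, and only one of
them extends to a decaying solution of the linearized equation. This is the origin of the positive frequency
condition. We recover the other polarization by moving the boundary in the normal direction, which changes $h$
by a multiple of the second fundamental form. The resulting problem is not elliptic. However, for the tensor
$\alpha\odot\beta$ it satisfies H\"ormander's bracket condition \cite{hor}, and it can be solved by the
Nash--Moser theorem. Diffeomorphisms moving the boundary also appear in \cite{fls}, and the role of the sign is
reminiscent of Kiremidjian's extension of CR structures to the concave side \cite{kir}.

This produces a metric with $W^+$ supported in the interior. In the second part we trade $W^+$ for many small
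copies of $\CPb$. That idea is due to Taubes \cite{tau}. We give a self-contained version of it, in the style of
the homogenization problem of Cioranescu and Murat \cite{cm}, which can be coupled to the boundary problem.

\section{The anti-self-duality equation}

Fix a collar $[0,1]\times M\subset X$ with coordinate $t$, and extend $t$ to $X$ so that $t>1$ outside the collar.
Thus $X$ is oriented by $-dt\wedge\vol_h$. Let $\cG$ be the set of smooth metrics on $X$ which equal $dt^2+h$
at the points of $M$. Set
\begin{align*}
\cS:=S^2T^*X|_M,&&A_g:=(L_{\pt}g)|_M\in C^\infty(M,\cS).
\end{align*}
For $g\in\cG$ the second fundamental form is $-\tfrac12A_g|_{TM}$.
We fix $p>4$. We write $\|\cdot\|_s$ and $\|\cdot\|_{k,p}$ for the norms of $H^s$ and $W^{k,p}$, and $|\cdot|_s$ for
the $C^{\lceil s\rceil}$ norm.

Choose a smooth reference metric $g_*$, and let $\cW=S^2_0\Lambda^+$ be its bundle of self-dual Weyl tensors.
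For another metric $g$, let $b=b(g_*,g)$ be the positive $g_*$-symmetric endomorphism with
$g(b\cdot,b\cdot)=g_*$. Viewing $W^+$ as a $4$-linear form, define
\[
\Theta(g)=\Theta_{g_*}(g):=b^*W^+(g).
\]
This is a section of $\cW$. Locally it has the form
\begin{equation}\label{div}
\Theta(g)=\partial\big(c(x,g)\,\partial g\big)+q(x,g,\partial g),
\end{equation}
with $c,q$ smooth and $q$ a quadratic polynomial in $\partial g$. Hence $\Theta$ is a smooth map from $W^{2,p}$
metrics to $L^p$, and it preserves weak convergence of sequences.

Let $D_g$ be the derivative of $\Theta$ at $g$. Set $D=D_{g_*}$, and let $D^*$ be its formal adjoint.
By naturality and conformal covariance of $W^+$,
\begin{equation}\label{nat}
(V,u)\mapsto D_g(L_Vg+ug)\quad\text{is a differential operator of order at most $1$.}
\end{equation}
Its coefficients are smooth functions of the $3$-jet of $g$, and they vanish if $g$ is anti-self-dual.

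We recall the standard facts about the symbol of $D$ (see e.g.\ \cite[\S3]{ks}). Up to a constant, the symbol
at $\zeta$ sends $\gamma$ to the $\cW$-component of the Kulkarni--Nomizu product
$(\zeta\otimes\zeta)\owedge\gamma$. For real $\zeta\neq0$ it is surjective, with kernel
$\{\zeta\odot w+ug_*\}$. The symbol of $DD^*$ is a positive multiple of $|\zeta|^4$. Modulo terms of order zero,
$D^*Z$ is a non-zero constant times $\nabla^a\nabla^cZ_{abcd}$.

\begin{lemma}\label{uc}
A solution of $D^*Z=0$ on a connected open set vanishes if it vanishes on a non-empty open subset.
Consequently, on a compact connected domain with smooth non-empty boundary, $DD^*$ defines isomorphisms
\begin{align*}
W^{4,p}\cap W^{2,p}_0\to L^p,&&H^{k+4}\cap H^2_0\to H^k\quad(k\geq-1).
\end{align*}
\end{lemma}
\begin{proof}
Solutions are smooth because $DD^*$ is elliptic. The tensor $Z'_{abd}=\nabla^cZ_{abcd}$ is self-dual in $a,b$, and
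$\nabla^aZ'_{abd}$ is of order zero in $Z$. For a bundle-valued self-dual $2$-form $\omega$, the Weitzenb\"ock formula
gives $\nabla^*\nabla\omega=2d^+d^*\omega$ modulo order zero. Therefore $\nabla^*\nabla(Z,Z')$ is a linear
expression of order one in $(Z,Z')$, and Aronszajn's unique continuation theorem \cite{aro} applies.

The Dirichlet problem for $DD^*$ is strongly elliptic and self-adjoint, so it is enough to prove injectivity.
An element of the kernel lies in $H^2_0$ and satisfies $D^*Z=0$. Its extension by zero across the boundary
still solves this equation, so it vanishes.
\end{proof}

\begin{lemma}\label{formal}
For every $A\in C^\infty(M,\cS)$ there is $g\in\cG$ with $A_g=A$ such that $W^+(g)$ vanishes to infinite order
along $M$. For every $F\in C^\infty(X,\cW)$ there is a smooth $\gamma=O(t^2)$ such that $D\gamma-F$ vanishes to
infinite order along $M$.
\end{lemma}
\begin{proof}
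For $k\geq2$, adding $t^k\gamma_k$ to a metric changes $\Theta$ by $O(t^{k-2})$. The coefficient of $t^{k-2}$ is
a non-zero multiple of the symbol at $dt$ applied to $\gamma_k$. Since this symbol is surjective, the Taylor
coefficients can be chosen recursively, and then summed by Borel's lemma. The linear statement is proved in the
same way.
\end{proof}

\begin{lemma}\label{reg}
Suppose that a compact $4$-manifold carries an anti-self-dual metric of class $W^{2,p}$ which is smooth near the
boundary. Then it carries a smooth anti-self-dual metric which agrees with the given one near the boundary.
\end{lemma}
\begin{proof}
On a small ball, solve $(6\nabla^*\nabla+\scal)\varphi=0$ with $0<\varphi\in W^{2,p}$, and take harmonic
coordinates for $\varphi^2g$. They are of class $W^{3,p}\subset C^2$. In these coordinates the new metric satisfies
\begin{align*}
W^+=0,&&\scal=0,&&\partial(g^{ij}\Gamma^k_{ij})=0.
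\end{align*}
This system has the form $c(g)\partial^2g=q(g,\partial g)$. Its symbol is injective: the first equation leaves
only $\zeta\odot w+ug$, the second forces $u=0$, and the third $w=0$. By elliptic regularity \cite{morrey} the
new metric is smooth, and even real-analytic, in these coordinates.

The ratio of two functions $\varphi$ as above is harmonic for one of the scalar-flat metrics, so the transition
maps are isometries between smooth metrics. We obtain a smooth structure in which the conformal class is smooth.
It is $C^2$-compatible with the original structure, and equal to it near the boundary. By Whitney's approximation
theorem the two structures are related by a diffeomorphism which is the identity near the boundary.
\end{proof}

\section{Contact forms and a subelliptic estimate}

For $0\neq\xi\in T^*M$, let $(e^1,e^2,\xi/|\xi|)$ be a positive orthonormal coframe, and set
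\[
m=m(\xi):=\tfrac1{\sqrt2}(e^1+ie^2).
\]
This covector is defined up to a phase, which can be chosen smoothly on small cones. We have an orthogonal
decomposition
\begin{equation}\label{dec}
\cS\otimes\bC=\bC\,(m\otimes m)\ \oplus\ \bC\,(\bar m\otimes\bar m)\ \oplus\
\{\xi\odot y+dt\odot y'+u(dt^2+h)\},
\end{equation}
where $y\in T^*M\otimes\bC$, $y'\in T^*X\otimes\bC$ and $u\in\bC$ are uniquely determined.
Let $\pi(\xi)$ be the projection on the first summand. Since $\pi(-\xi)=\overline{\pi(\xi)}$, it is the principal
symbol of an operator preserving real sections. The same holds for the other two projections.

We use the Poisson bracket $\{f,f'\}=\partial_\xi f\,\partial_xf'-\partial_xf\,\partial_\xi f'$. Call a real section
$A$ of $\cS$ \emph{admissible} if the function $a(x,\xi):=\langle A,m\otimes m\rangle$, defined with the bilinear
pairing, satisfies
\begin{equation}\label{adm}
\{\re a,\im a\}>0\quad\text{wherever }a=0.
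\end{equation}
This condition does not depend on the phase of $m$. It is invariant under multiplying $A$ by a non-zero constant,
and it is open in the $C^1$ topology.

\begin{lemma}\label{contact}
There exist pointwise independent negative contact forms $\alpha,\beta$ on $M$. For any such pair,
$\alpha\odot\beta$ is admissible.
\end{lemma}
\begin{proof}
By the Lutz--Martinet theorem \cite[Theorem 4.3.1]{gei}, every homotopy class of cooriented plane fields on a closed
oriented $3$-manifold contains a positive contact structure. Since $M$ is parallelizable, applying this to $-M$
gives a negative contact form $\alpha$ whose kernel is a trivial bundle. So there is a $1$-form $\theta$ pointwise
independent of $\alpha$, and we may take $\beta=\alpha+\epsilon\theta$ with $\epsilon>0$ small.

For $A=\alpha\odot\beta$ we have $a=2\langle\alpha,m\rangle\langle\beta,m\rangle$. This vanishes exactly when $\xi$ is
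proportional to $\alpha$ or to $\beta$, and then only one factor vanishes. The form $-\alpha$ is also a negative
contact form, so by symmetry and homogeneity it suffices to consider $\xi=\alpha$.

Choose a positive local orthonormal frame $E_1,E_2,E_3$ with $E_3=\alpha^\sharp/|\alpha|$, and let
$\xi_j=\xi(E_j)$, $m_j=m(E_j)$. Then $m_3=-(m_1\xi_1+m_2\xi_2)/\xi_3$. At our point $\xi_1=\xi_2=0$ and
$m_2=im_1\neq0$. Hence $da=c\,d(\xi_1+i\xi_2)$ there, for some complex $c\neq0$, and
\[
\{\re a,\im a\}=|c|^2\{\xi_1,\xi_2\}=|c|^2\alpha([E_1,E_2])=-|c|^2d\alpha(E_1,E_2)>0.\qedhere
\]
\end{proof}

We use Hamilton's language of smooth tame maps, and two of his results
\cite[Theorems II.3.1.1 and III.1.1.3]{ham}.
\begin{enumerate}
\item If a smooth tame family of linear maps is invertible, and the inverses are continuous and satisfy tame
estimates, then they form a smooth tame family.
\item If the derivative of a smooth tame map between tame Fr\'echet spaces has a smooth tame family of right
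inverses near a point, then the map has a smooth tame local right inverse through that point.
\end{enumerate}
Whenever we use (1), continuity follows from the estimates and the resolvent identity.
In the estimates below, the parameter $A$ or $g$ stays in a small $C^\infty$ neighborhood of a fixed one.
The number $r$ does not depend on the Sobolev index, and may be increased finitely many times.
The constant in $\lesssim$ may depend on the Sobolev index.

Let $\Lambda=(1+\nabla^*\nabla)^{1/2}$ on the tensor bundles over $(M,h)$. Let $P$ be a real classical
pseudodifferential operator of order $0$ on $\cS$ with principal symbol $1-\pi$. For sections $\phi,z$ of $\cS$
and a function $\nu$ on $M$, define
\[
T_A(\phi,\nu,z):=P\phi+\nu A+\Lambda^{-1}z.
\]

\begin{proposition}\label{model}
For $A$ near an admissible section, $T_A$ has a smooth tame family of right inverses $S_A$, and for $s\geq0$
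\[
\|S_Ay\|_s\lesssim\|y\|_{s+1/2}+|A|_{s+r}\|y\|_{1/2}.
\]
\end{proposition}
\begin{proof}
The adjoint is $T_A^*u=(P^*u,\langle A,u\rangle,\Lambda^{-1}u)$. We first prove that
\begin{equation}\label{sub}
\|u\|_{-1/2}\leq C\|T_A^*u\|_0.
\end{equation}
Take finitely many real functions $\theta(x,\xi)$, homogeneous of degree $0$, with $\sum\theta^2=1$, each supported in
a cone where $m$ is chosen smoothly. Let $0\leq\tilde\theta\leq1$ be homogeneous, supported in the same cone, and
equal to $1$ near the support of $\theta$. Let $e=m\otimes m$, with Hermitian dual $e^*$, and set
\begin{align*}
v_\theta=\Op(\theta e^*)u,&&B=\Op(\tilde\theta a),&&B'=\Op(1-\tilde\theta).
\end{align*}
We have $\theta ae^*=\theta\langle A,\cdot\rangle-\theta\langle A,(1-\pi)\,\cdot\rangle$ and
$(1-\tilde\theta)\theta=0$. Therefore
\[
\|Bv_\theta\|_0+\|B'v_\theta\|_0+\|v_\theta\|_{-1}\leq C\|T_A^*u\|_0.
\]
The scalar operator $[B^*,B]+C_0(B^*\Lambda^{-1}B+B'^*\Lambda^{-1}B')$ has order $-1$ and principal symbol
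\[
2\{\re(\tilde\theta a),\im(\tilde\theta a)\}+C_0|\xi|^{-1}\big(|\tilde\theta a|^2+(1-\tilde\theta)^2\big).
\]
The second term vanishes only where $\tilde\theta=1$ and $a=0$, and there the first is positive by \eqref{adm}.
So the symbol is positive for $C_0$ large. Since $\langle[B^*,B]v,v\rangle\leq\|Bv\|_0^2$, G\aa rding's inequality gives
$\|v_\theta\|_{-1/2}\leq C\|T_A^*u\|_0$. Finally, $u=P^*u+\sum\Op(\theta e)v_\theta$ modulo an operator of order $-1$
applied to $u$. This proves \eqref{sub}. The constants involve only a lower bound for the above symbol and
finitely many derivatives of $A$, so they are locally uniform in $A$.

For $0\leq\mu\leq1$, append to $T_A$ a fourth component $\sqrt\mu\,\mathrm{Id}$ and call the result $T$, so that
$TT^*=T_AT_A^*+\mu$. Let $u$ be smooth, and put $w=T^*u$, $y=Tw$. Write
\begin{align*}
\Lambda^sw=T^*\Lambda^su+r_1,&&T\Lambda^sw=\Lambda^sy+r_2.
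\end{align*}
By \eqref{sub}, $\|u\|_{s-1/2}\leq C(\|w\|_s+\|r_1\|_0)$. Pairing the first identity with $\Lambda^sw$ gives
\[
\|w\|_s^2\leq(\|y\|_{s+1/2}+\|r_2\|_{1/2})\|u\|_{s-1/2}+\|w\|_s\|r_1\|_0.
\]
Hence
\begin{equation}\label{energy}
\|w\|_s+\|u\|_{s-1/2}\leq C(\|y\|_{s+1/2}+\|r_1\|_0+\|r_2\|_{1/2}).
\end{equation}
For $s=0$ the remainders vanish. In general they are commutators with $\Lambda^s$, whose principal symbol is
scalar, so
\begin{align*}
\|r_1\|_0\lesssim\|u\|_{s-1}+|A|_{s+r}\|u\|_{-1/2},&&
\|r_2\|_{1/2}\lesssim\|w\|_{s-1/2}+|A|_{s+r}\|w\|_0.
\end{align*}
To see the dependence on $A$, write $\Lambda^s=\Lambda^{s'}\Lambda^{2j}$ with $0\leq s'<2$, and apply the Leibniz
rule and interpolation to the differential operator $\Lambda^{2j}$. The norms $\|u\|_{s-1}$ and $\|w\|_{s-1/2}$ are
half a derivative weaker than those on the left of \eqref{energy}. Interpolating with the case $s=0$, we get
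\[
\|w\|_s+\|u\|_{s-1/2}\lesssim\|y\|_{s+1/2}+|A|_{s+r}\|y\|_{1/2},
\]
uniformly in $\mu$. For $\mu>0$ the operator $TT^*$ is positive and elliptic of order $0$, hence invertible on smooth
sections. Letting $\mu\to0$ shows that $T_AT_A^*$ is invertible too, with the same estimates.
We take $S_A=T_A^*(T_AT_A^*)^{-1}$.
\end{proof}

\section{Prescribing the self-dual Weyl tensor}

In this section the reference metric $g_*$ belongs to $\cG$, and $A_{g_*}$ is admissible. Fix $t_0\in(0,1)$ and a
smooth function $\chi(t)\geq0$ which equals $1$ near $t=0$ and is positive exactly for $t<t_0$. The metric $g$ ranges
over a small neighborhood of $g_*$ in $\cG$.

We first construct approximate solutions of $D_g\gamma=0$ concentrated near the boundary.

\begin{lemma}\label{layer}
There are an operator $P$ as in the previous section, independent of $g$, and a smooth tame family of linear maps
\[
C^\infty(M,\cS)\oplus C^\infty(M)\ni w=(\phi,\nu)\longmapsto\gamma_g(w)\in C^\infty(X,S^2T^*X),
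\]
such that $\gamma_g(w)$ is supported in $\{\chi=1\}$ and, for all integers $k\geq0$,
\begin{align*}
\gamma_g(w)|_M=P\phi+\nu A_g,&&
\|D_g\gamma_g(w)\|_k\lesssim\|w\|_{k+1/2}+|g|_{k+r}\|w\|_{1/2}.
\end{align*}
\end{lemma}
\begin{proof}
Identify the bundles over the collar with pull-backs from $M$. Let $\chi_0(t)$ equal $1$ near $0$ and be supported
in $\{\chi=1\}$. By the spectral theorem,
$\int_0^1\|t^j\Lambda^se^{-t\Lambda}\phi\|_0^2\,dt\leq C\|\phi\|^2_{s-j-1/2}$. So for a pseudodifferential operator
$B$ of order $d$ on $M$ and integers $j,k\geq0$,
\begin{equation}\label{poisson}
t^jBe^{-t\Lambda}:H^{k+d-j-1/2}(M)\to H^k([0,1]\times M)\quad\text{is bounded.}
\end{equation}

Let $\Pi$ be a real operator of order $0$ whose principal symbol is the projection on the second summand of
\eqref{dec}, and put $K\phi=\chi_0\Pi e^{-t\Lambda}\phi$. Along $M$, the top order coefficients of $D_g$ are the
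same for all $g\in\cG$. Thus
\[
D_g=\sum_{j=0}^2B_j\pt^j+tD'_g+D''_g,
\]
where $B_j$ is a fixed differential operator of order $2-j$ on $M$, while $D'_g$ and $D''_g$ have orders $2$ and $1$
and coefficients which are tame in $g$.

The symbol of order $2$ of $\sum B_j\Pi(-\Lambda)^j$ is obtained by applying the symbol of $D$ at
$\zeta=\xi+i|\xi|dt$ to $\bar m\otimes\bar m$. The result is a multiple of the $\cW$-component of
$(\zeta\wedge\bar m)\otimes(\zeta\wedge\bar m)$. For $\xi=e^3$,
\[
\sqrt2\,\zeta\wedge\bar m=(dt\wedge e^2+e^3\wedge e^1)+i(dt\wedge e^1+e^2\wedge e^3).
\]
This form is anti-self-dual for the orientation $-dt\wedge e^1\wedge e^2\wedge e^3$. So the symbol vanishes, and
$\sum B_j\Pi(-\Lambda)^j$ has order $1$. By \eqref{poisson}, $D_gK\phi$ satisfies the required estimate.

Next choose real operators $Y,Y',U$ of orders $-1,0,0$, from $\cS$ to $TM$, $TX|_M$ and $\bR$ respectively, such that
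the principal symbol of
\[
P'\phi:=L_{Y\phi}h+dt\odot(Y'\phi)^\flat+(U\phi)(dt^2+h)
\]
is the projection on the third summand of \eqref{dec}. Set $V_0=Y\phi+\nu\pt$, $V_1=Y'\phi-\nabla\nu$, and
\begin{align*}
V=\chi_0\big(e^{-t\Lambda}V_0+te^{-t\Lambda}(V_1+\Lambda V_0)\big),&&u=\chi_0e^{-t\Lambda}U\phi.
\end{align*}
Along $M$ we have $V=V_0$ and $\pt V=V_1$, hence
\[
(L_Vg+ug)|_M=L_{Y\phi}h+\nu A_g+dt\odot(d\nu+V_1^\flat)+(U\phi)(dt^2+h)=P'\phi+\nu A_g.
\]
By \eqref{poisson}, $\|V\|_{k+1}+\|u\|_{k+1}\lesssim\|w\|_{k+1/2}$. By \eqref{nat}, $D_g(L_Vg+ug)$ therefore satisfies
the required estimate as well. We take $\gamma_g(w)=K\phi+L_Vg+ug$ and $P=\Pi+P'$.
\end{proof}

Let $\cV$ be the tame space of pairs $(Z,\gamma)$, where $Z\in C^\infty(X,\cW)$ and $\gamma$ is a smooth symmetric
$2$-tensor vanishing at the points of $M$. Put
\[
v(Z,\gamma):=(1-\chi)D^*Z+\chi\gamma.
\]
For small $(Z,\gamma)$ the metric $g_*+v(Z,\gamma)$ lies in $\cG$. On $\{t\geq t_0\}$ it equals $g_*+D^*Z$, which will
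make the interior equation elliptic.

\begin{proposition}\label{nm}
There are a finite-dimensional space $E\subset C_c^\infty(\{t>t_0\},\cW)$ and a continuous map
$f\mapsto(Z_f,\gamma_f,e_f)\in\cV\times E$, defined near $0\in C^\infty(X,\cW)$ and vanishing at $0$, such that
\[
\Theta\big(g_*+v(Z_f,\gamma_f)\big)=\Theta(g_*)+f+e_f.
\]
\end{proposition}
\begin{proof}
By the Nash--Moser theorem, it suffices to choose $E$ so that the maps $(Z,\gamma,e)\mapsto D_gv(Z,\gamma)-e$ have a
smooth tame family of right inverses. All tensors constructed below have the form $\gamma=D^*Z+\gamma'$, with $\gamma'$
supported in $\{\chi=1\}$. If such a $\gamma$ vanishes along $M$, then $(Z,\gamma)\in\cV$ and $v(Z,\gamma)=\gamma$.

\emph{Step 1: the boundary condition modulo finite rank.} By Lemma \ref{uc}, the Dirichlet problem for $D_gD^*$ is
invertible for $g$ near $g_*$. Let $G_g=D^*(D_gD^*)^{-1}$. This is a smooth tame family of right inverses of $D_g$,
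with the usual elliptic estimate
\[
\|G_gF\|_{k+2}\lesssim\|F\|_k+|g|_{k+r}\|F\|_0.
\]
(One commutes the equation with vector fields tangent to $M$, solves for the normal derivatives, and interpolates.)

Given a section $y$ of $\cS$, write $S_{A_g}y=(w,z)$ with $w=(\phi,\nu)$, and set
\[
\Gamma_gy:=\gamma_g(w)-G_gD_g\gamma_g(w).
\]
Then $D_g\Gamma_gy=0$ and $(\Gamma_gy)|_M=y+C_gy$, where $C_gy=-\Lambda^{-1}z-(G_gD_g\gamma_g(w))|_M$.
The map $S_{A_g}$ loses half a derivative. By Lemma \ref{layer} and the trace theorem, the map from $(w,z)$ to $C_gy$
gains a full derivative. Thus for integers $j\geq1$,
\begin{equation}\label{gain}
\|C_gy\|_{j+1/2}\lesssim\|y\|_j+|g|_{j+r}\|y\|_1.
\end{equation}
Fix a spectral projection $J$ of $\Lambda$, of finite rank, such that $(1-J)C_g$ has norm at most $\frac12$ on $H^1$
for all $g$ in our neighborhood. Then $1+(1-J)C_g$ is invertible on $H^1$. By \eqref{gain} and interpolation, its
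inverse preserves smoothness and satisfies tame estimates. For $F\in C^\infty(X,\cW)$ define
\begin{align*}
y=-\big(1+(1-J)C_g\big)^{-1}(G_gF)|_M,&&Q_gF=G_gF+\Gamma_gy.
\end{align*}
Then $D_gQ_gF=F$ and $(Q_gF)|_M=JC_gy$. Extend a basis of the range of $J$ to smooth tensors $n_i$ supported in
$\{\chi=1\}$. We obtain smooth tame linear forms $\ell_i(g,\cdot)$ such that $Q_gF-\sum\ell_i(g,F)n_i$ vanishes along $M$.

\emph{Step 2: the space $Dv(\cV)+C_c^\infty(\{t>t_0\},\cW)$ is dense in $C^\infty(X,\cW)$.} Let $U$ be a continuous
linear form which annihilates it. In the interior of $X$, $U$ is a distribution. Testing against
$v(Z,D^*Z)=D^*Z$ with $Z$ compactly supported gives $DD^*U=0$, so $U$ is smooth there. It vanishes for $t>t_0$.
Testing against $v(0,\gamma)$ gives $D^*U=0$ for $0<t<t_0$. So $D^*U=0$ in the whole interior, and $U$ vanishes
there by Lemma \ref{uc}.

Sections which vanish to infinite order along $M$ are limits of sections with compact support in the interior,
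so $U$ annihilates them. By Lemma \ref{formal}, they span $C^\infty(X,\cW)$ together with $Dv(\cV)$. Hence $U=0$.

\emph{Step 3: the finite rank correction.} By Step 2, we can choose $v_i\in v(\cV)$ and
$e_i\in C_c^\infty(\{t>t_0\},\cW)$ so that the sections $\rho_i(g):=D_g(v_i-n_i)-e_i$ are as small as we wish at $g=g_*$.
We arrange that the matrix $\big(\ell_i(g,\rho_j(g))\big)$ has norm less than $1$ at $g_*$, hence near $g_*$.
Let $E$ be the span of the $e_i$. We have
\[
D_g\Big(Q_gF+\sum\ell_i(g,F)(v_i-n_i)\Big)-\sum\ell_i(g,F)e_i=F+\sum\ell_i(g,F)\rho_i(g).
\]
The operator on the right can be inverted by inverting a finite matrix. Composing with its inverse gives the desired
family.
\end{proof}

\section{Blow-ups as sources}

We now show that a small copy of $\CPb$ can be replaced by a right-hand side in the equation for $\Theta$. This allows
us to work on the fixed manifold $X$.

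Let $\delta$ be the Euclidean metric on $\bR^4$, and $B_r$ the ball of radius $r$. Identify $\bR^4$ with $\bC^2$ by a
positive orthogonal complex structure $I$. Let $H[\varphi]$ be the symmetric tensor associated with
$\frac i2\partial\bar\partial\varphi$, so that $\delta=H[|z|^2]$. The Burns metrics
\begin{align*}
g^\lambda=\delta+\lambda^2H,&&H:=H[\log|z|^2],&&\lambda>0,
\end{align*}
are complete anti-self-dual metrics on the blow-up $\Bl\cong\bR^4\#\CPb$ of the origin. The metric
$(1+|z|^2)^{-2}g^1$ is the Fubini--Study metric on $\CPb\setminus\{\infty\}$, see \cite{leb88}.

On $(\Bl,g^\lambda)$, set $\rho=(|z|^2+\lambda^2)^{1/2}$ and define
\[
\|k\|_{W^{j,p}_\tau}=\sum_{i\leq j}\|\rho^{\,i-\tau-4/p}\,\nabla^ik\|_{L^p}.
\]

\begin{lemma}\label{burns}
With $g^\lambda$ as reference metric, $D:W^{2,p}_{-3/2}\to W^{0,p}_{-7/2}$ has a right inverse $G^\lambda$ whose norm
does not depend on $\lambda$.
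\end{lemma}
\begin{proof}
We construct $G^1$, and obtain $G^\lambda$ from it by dilation. The elliptic operator $DD^*$ is asymptotic to a multiple
of $\Delta^2$, whose indicial roots are integers. So $DD^*:W^{4,p}_{1/2}\to W^{0,p}_{-7/2}$ is Fredholm \cite{lm}.
Thus $D$ has a bounded right inverse on a closed subspace of finite codimension, and it remains to show that its range
is dense.

The linearized operator of the Fubini--Study metric on $\CPb$ is surjective, that is, this metric is unobstructed
\cite{df}. Given a smooth $F$ with compact support in $\Bl$, we use conformal covariance and solve the equation
$D\gamma=F$ on $\CPb$. Every $1$-jet of a symmetric $2$-tensor at a point is the $1$-jet of a Lie derivative of the
metric. By \eqref{nat}, we may therefore assume that the $1$-jet of $\gamma$ vanishes at $\infty$. The corresponding
solution on $\Bl$ satisfies $\nabla^i\gamma=O(\rho^{-2-i})$ for $i\leq2$, so it lies in $W^{2,p}_{-3/2}$.
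\end{proof}

Let $Q_I=\omega_I\otimes\omega_I-\frac13\mathrm{Id}\in S^2_0\Lambda^+$, where $\omega_I$ is the K\"ahler form scaled to
unit length. A map will be called \emph{weakly continuous} if it preserves weak convergence of sequences.

\begin{proposition}\label{one}
There are constants $\eta,C>0$ and $c\neq0$, independent of $I$, and a weakly continuous map
$(u,s)\mapsto\sigma_I(u,s)\in L^p(B_2,S^2_0\Lambda^+)$, defined for $0<s<\eta$ and symmetric tensors $u$ on $B_2$ with
$\|u\|_{2,p}\leq\eta$, such that:
\begin{enumerate}
\item $\|\sigma_I(u,s)\|_{L^p}\leq Cs$ and
$\big|\int_{B_2}\sigma_I(u,s)-csQ_I\big|\leq Cs\big(\|u-u(0)\|_{2,p}+s\big)$;
\item if $\Theta_\delta(\delta+u)=\sigma_I(u,s)$, then $B_2\#\CPb$ has an anti-self-dual metric of class $W^{2,p}$ which
equals $\delta+u$ near $\partial B_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\ell$ be the positive symmetric linear map with $\ell^*\delta=\delta+u(0)$. Write $\delta+u=\ell^*(\delta+u')$, so that
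$u'(0)=0$. Put $\vartheta=\|u-u(0)\|_{2,p}$ and $\lambda^2=s\det\ell$. For $\eta$ small,
$\ell B_{4/3}\subset B_{3/2}\subset\ell B_2$, and on $B_{3/2}$
\begin{align}\label{uprime}
|u'|\leq C\vartheta|z|,&&|\partial u'|\leq C\vartheta,&&\|\partial^2u'\|_{L^p}\leq C\vartheta.
\end{align}
Let $\kappa$ be a fixed smooth function of $|z|/\lambda$, equal to $0$ for $|z|\leq\lambda$ and to $1$ for $|z|\geq2\lambda$.
On the region $\{|z|\leq3/2\}\subset\Bl$ we solve for $k$ the equation
\begin{equation}\label{glue}
\Theta_{g^\lambda}(g^\lambda+\kappa u'+k)=\kappa\,b(g^\lambda,\delta)^*\,\Theta_\delta(\delta+u').
\end{equation}

For $k=0$, the difference of the two sides vanishes on $\{|z|\leq\lambda\}$. Elsewhere it is bounded by
\begin{equation}\label{err}
C\lambda^2\rho^{-2}\big(|\partial^2u'|+\rho^{-1}|\partial u'|+\rho^{-2}|u'|\big).
\end{equation}
For $\lambda\leq|z|\leq2\lambda$ this holds because $g^\lambda$ is anti-self-dual and $\rho$ is comparable to $\lambda$.
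For $|z|\geq2\lambda$, subtract the zero term $\Theta_{g^\lambda}(g^\lambda)$. The difference becomes a scale-covariant
expression in the $2$-jets of $\lambda^2H$ and $u'$, affine in the second derivatives, which vanishes when either jet is zero.
Since $|\partial^iH|\leq C|z|^{-2-i}$, this gives \eqref{err}. By \eqref{uprime}, the norm of \eqref{err} in
$W^{0,p}_{-7/2}$ is at most $C\lambda^2\vartheta$.

By \eqref{div} and the Sobolev inequality on dyadic annuli, the derivatives of $\Theta_{g^\lambda}$ at $g^\lambda+y$ and at
$g^\lambda$ differ, as operators $W^{2,p}_{-3/2}\to W^{0,p}_{-7/2}$, by at most
\[
C\Big(\sup\big(|y|+\rho|\nabla y|\big)+\|\rho^{2-4/p}\nabla^2y\|_{L^p}\Big),
\]
provided this is small. For $y=\kappa u'+k$ it is at most $C(\vartheta+\lambda^{-3/2}\|k\|_{W^{2,p}_{-3/2}})$.
We look for $k=G^\lambda F$, with $F$ extended by zero outside our region. For $\eta$ small, \eqref{glue} becomes the fixed
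point equation of a contraction on the ball $\|F\|_{W^{0,p}_{-7/2}}\leq\lambda^2$. It has a unique solution in this ball, and
\begin{equation}\label{ksmall}
\|k\|_{W^{2,p}_{-3/2}}\leq C\lambda^2\vartheta.
\end{equation}
The solution is weakly continuous in $(u,s)$. Indeed, along a weakly convergent sequence $\ell$ and $\lambda$ converge, and
both sides of \eqref{glue} pass to weak limits. So every weak limit of the sections $F$ is the unique solution for the
limiting data.

Let $\psi$ be a cut-off function supported in $B_{4/3}$ and equal to $1$ near $\overline{B_1}$. On $B_2\setminus B_1$ define
\begin{align*}
u''=\psi\,\ell^*(\lambda^2H+k),&&\sigma_I(u,s)=\Theta_\delta(\delta+u)-\Theta_\delta(\delta+u+u''),
\end{align*}
and let $\sigma_I(u,s)=0$ on $B_1$.

Suppose that $\Theta_\delta(\delta+u)=\sigma_I(u,s)$. Then $\delta+u+u''$ is anti-self-dual on $B_2\setminus B_1$. Also
$\delta+u$ is anti-self-dual on $B_1$, so by \eqref{glue} the metric $g^\lambda+\kappa u'+k$ is anti-self-dual on the blow-up of
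$\ell B_1$. Near $\partial B_1$, the pull-back of this metric by $\ell$ is given by the same formula as $\delta+u+u''$.
This proves (2).

By \eqref{ksmall}, on $B_2\setminus B_1$ we have in $L^p$
\[
\sigma_I(u,s)=-\lambda^2D_{\ell^*\delta}(\psi\,\ell^*H)+O\big(s(\vartheta+s)\big),
\]
where the reference metric is now $\delta$. Choose a smooth function $\varphi$ equal to $\log|z|^2$ for $|z|\geq1/2$. The operator
$D_{\ell^*\delta}$ is homogeneous of order $2$ with constant coefficients, so $D_{\ell^*\delta}(\psi\,\ell^*H[\varphi])$ has integral
zero over $B_2$. Moreover $D_{\ell^*\delta}(\ell^*\gamma)(x)=(D_\delta\gamma)(\ell x)$. Therefore
\[
\int_{B_2}\sigma_I(u,s)=s\int_{\ell B_1}D_\delta H[\varphi]+O\big(s(\vartheta+s)\big).
\]
A K\"ahler metric satisfies $W^+=\frac14\scal\cdot Q_I$, see \cite{besse}. Linearizing, $D_\delta H[\varphi]$ is a non-zero
universal constant times $(\Delta^2\varphi)Q_I$. Since $\Delta\log|z|^2=4|z|^{-2}$, we find
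$\int_{\ell B_1}\Delta^2\varphi=-16\pi^2$. This proves (1).
\end{proof}

Next we distribute $N$ such sources so as to approximate a given section of $\cW$. Let $K$ be a compact domain in the
interior of $X$, and $U$ an open neighborhood of $K$ whose closure misses $M$.

\begin{proposition}\label{many}
Given $C_0>0$, there are $\eta_0,C_1>0$ with the following property. For every $R>0$ and all large $N$, there is a weakly
continuous map $(g,F)\mapsto\sigma_N(g,F)\in L^p(X,\cW)$, defined for metrics $g$ on $U$ and sections $F$ supported in $K$ with
\begin{align*}
|g-g_*|_0\leq\eta_0,&&\|g-g_*\|_{2,p}\leq R,&&|F|_1\leq C_0,
\end{align*}
such that:
\begin{enumerate}
\item $\sigma_N(g,F)$ has compact support in $U$, and $\|\sigma_N(g,F)-F\|_{L^p}\leq C_1$;
\item $\sigma_N(g,F)-F\to0$ in $H^{-1}$ as $N\to\infty$, uniformly in $(g,F)$;
\item if $\Theta(g)=\sigma_N(g,F)$ on $U$, then $U\#N\CPb$ has an anti-self-dual metric of class $W^{2,p}$ which equals $g$ outside
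a compact set.
\end{enumerate}
\end{proposition}
\begin{proof}
The tensors $Q_I$ span $S_0^2\Lambda^+$, and their sum over an orthonormal triple of complex structures is zero. So we can
choose $I_1,\dots,I_q$ such that the $Q_{I_j}$ span and have sum zero. On any bounded subset of $S_0^2\Lambda^+$ there are then
affine functions $\theta_j\geq1$ with
\begin{equation}\label{pos}
c\sum_{j=1}^q\theta_j(\Phi)\,Q_{I_j}=\Phi.
\end{equation}
Fix $2q$ disjoint closed balls of radius $2$ inside some open ball $B_L\subset\bR^4$.

Choose $x_1,x_2,\ldots\in K$ successively, with $x_{n+1}$ at maximal $g_*$-distance $d_n$ from $\{x_1,\dots,x_n\}$. The first $n$ points
are $d_n$-separated and $d_n$-dense in $K$, so $nd_n^4\leq C$. Write $N=nq+n'$ with $0\leq n'<q$, and put $\epsilon=d_n/2L$.
Partition $K$ into measurable sets $K_1,\dots,K_n$, with $K_i$ within distance $d_n$ of $x_i$. The tensors
\[
\Phi_i=\epsilon^{-4}\vol(K_i)\,F(x_i)
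\]
are bounded independently of $N$ and $F$. We choose the $\theta_j$ for this bound.

Around $x_i$ use oriented normal coordinates for $g_*$, dilated by $\epsilon^{-1}$. The coordinate balls $B_L$ are pairwise disjoint,
and on each of them $\epsilon^{-2}g_*=\delta+O(\epsilon^2)$. On the $j$-th ball of radius $2$, recentered at the origin, write
$\epsilon^{-2}g=\delta+u_{ij}$. Since $p>4$,
\begin{align*}
|u_{ij}(0)|\leq C(\eta_0+\epsilon^2),&&\|u_{ij}-u_{ij}(0)\|_{2,p}\leq C_R\,\epsilon.
\end{align*}
So Proposition \ref{one} applies if $\eta_0$ is small and $N$ is large. For $j\leq q$ we put on this ball the source
$\sigma_{I_j}(u_{ij},\epsilon^2\theta_j(\Phi_i))$. Around $x_1$ we also use $n'$ of the remaining balls, with sources
$\sigma_{I_1}(u_{1j},\epsilon^2)$. This makes $N$ balls in all.

In orthonormal frames, $\Theta(g)=\epsilon^{-2}\iota\,\Theta_\delta(\delta+u_{ij})$. Here $\iota=1+O(\epsilon^2)$ is the linear isomorphism
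which accounts for the change of reference metric, and it depends only on the point and on the value of $g$ there. We define
$\sigma_N(g,F)$ as $\epsilon^{-2}\iota$ applied to the chosen source on each of the $N$ balls, and as $0$ elsewhere.

Weak continuity and (3) follow from Proposition \ref{one}. Each ball contributes at most $C\epsilon^4$ to $\|\sigma_N\|_{L^p}^p$, with $C$
independent of $R$. This gives (1). By \eqref{pos}, the integral of $\sigma_N$ over the first $q$ balls around $x_i$ equals
$\vol(K_i)F(x_i)+O_R(\epsilon^5)$. Hence for every $C^1$ section $\phi$,
\[
\Big|\int_X\langle\sigma_N-F,\phi\rangle\Big|\leq C_R(n\epsilon^5+\epsilon^4)|\phi|_1\leq C_R'\,\epsilon\,|\phi|_1.
\]
Together with (1) and the compactness of $L^p\subset H^{-1}$, this proves (2).
\end{proof}

\section{Conclusion}

It remains to couple Propositions \ref{nm} and \ref{many}. The first one loses derivatives. We recover them from interior
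elliptic regularity, in a shell which separates the boundary from the blow-ups.

\begin{proof}[Proof of theorem \ref{main}]
By Lemmas \ref{formal} and \ref{contact}, there is $g_0\in\cG$ with admissible $A_{g_0}=-2\,\alpha\odot\beta$, such that $W^+(g_0)$
vanishes to infinite order along $M$. Apply Proposition \ref{nm} with reference metric $g_0$, taking for $f$ the product of
$-\Theta(g_0)$ with a cut-off function of $t/\epsilon$ equal to $1$ near $M$. This $f$ tends to $0$ in $C^\infty$ with $\epsilon$.
We obtain a metric $g_*\in\cG$, as close to $g_0$ as we wish, which is anti-self-dual near $M$ and has admissible $A_{g_*}$.
From now on this is the reference metric.

Choose $t_0$ so that $g_*$ is anti-self-dual near $\{t\leq t_0\}$, and apply Proposition \ref{nm} again. Write
\begin{align*}
g_f=g_*+v(Z_f,\gamma_f),&&F_f=\Theta(g_*)+e_f.
\end{align*}
Choose $d>0$ so small that $t_0+4d<1$ and that $\Theta(g_*)$ and all elements of $E$ are supported in $K:=\{t\geq t_0+4d\}$. Set
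\begin{align*}
\Omega=\{t\geq t_0\},&&\Sigma=\{t_0+d\leq t\leq t_0+2d\},&&U=\{t>t_0+3d\}.
\end{align*}
Fix a cut-off function $\psi$ equal to $1$ near $\{t\leq t_0+d\}$ and to $0$ near $\{t\geq t_0+2d\}$. Let $\eta_0,C_1$ be given by
Proposition \ref{many} for $C_0=|\Theta(g_*)|_1+1$.

On $\Omega$ consider the quasilinear elliptic operator $\cF(Z):=\Theta(g_*+D^*Z)$. Its derivative at $0$ is $DD^*$, and
$\cF(Z_f)=F_f+f$. By Lemma \ref{uc} and the implicit function theorem, for small $f$ there is $Z'_f\in W^{4,p}(\Omega)$,
continuous in $f$ and zero for $f=0$, with
\begin{align*}
\cF(Z'_f)=F_f,&&Z'_f-Z_f\in W_0^{2,p}(\Omega).
\end{align*}
By \eqref{div}, for $|g-g_*|_1$ small we have on $\Omega$
\begin{align}
\|(D_g-D)y\|_{-1}&\leq C|g-g_*|_1\|y\|_1,\label{weak}\\
\|(D_g-D)y\|_{L^p}&\leq C\big(|g-g_*|_1\|y\|_{2,p}+\|g-g_*\|_{2,p}\,|y|_0\big).\label{strong}
\end{align}

\emph{Step 1: two convex sets.} We choose, in this order, a small $\eta_1>0$, a neighborhood $\cU$, a large $R\geq1$, a small $\tau>0$,
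and a large $N$. Let $\cU$ be a closed convex neighborhood of $0$ in $C^\infty(X,\cW)$ on which
$\|Z_f\|_{4,p}+\|Z'_f\|_{4,p}\leq\eta_1$, $|F_f|_1\leq C_0$, and the second fundamental form of $g_f$ lies in the prescribed neighborhood.
Let
\[
\cK_2=\{Y\in W^{4,p}\cap W^{2,p}_0(\Omega,\cW):\ \|Y\|_{4,p}\leq R,\ \|Y\|_3\leq\tau\}.
\]
Since $W^{4,p}\subset C^3$ is compact, for $\tau$ small all $Y\in\cK_2$ satisfy $|Y|_3\leq\eta_1$.
For $f\in\cU$ and $Y\in\cK_2$ put
\[
f^\sharp:=\cF(Z'_f+\psi Y)-\cF(Z'_f)\in L^p(\Omega).
\]

Suppose for a moment that
\begin{equation}\label{shell}
\cF(Z'_f+Y)=0\quad\text{on }\{t_0<t<t_0+3d\}.
\end{equation}
The section $Z'_f$ solves the same equation in this shell. So $f^\sharp$ is supported in the interior of $\Sigma$. By interior
elliptic regularity, $Z'_f$ and $Z'_f+Y$ are smooth on $\Sigma$, with bounds in every $C^k$ which are independent of $f$, $Y$ and $\tau$.
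Hence $|f^\sharp|_k\leq M_k$, for constants $M_k$ with the same independence. By interpolation, $Y\to0$ in $C^\infty(\Sigma)$ uniformly
as $\tau\to0$. So for $\tau$ small, \eqref{shell} implies that $f^\sharp$ belongs to
\[
\cK_1:=\{f\in\cU:\ \operatorname{supp}f\subset\Sigma,\ |f|_k\leq M_k\text{ for all }k\}.
\]
The set $\cK_1$ is convex and compact in $C^\infty$, so its topology is also induced by $H^{-1}(\Omega)$. Let
$\operatorname{pr}:H^{-1}(\Omega)\to\cK_1$ be the nearest point projection. We give $\cK_2$ the weak topology, in which it is compact and
metrizable.

\emph{Step 2: the fixed point.} For $(f,Y)\in\cK_1\times\cK_2$, let $g=g_*+D^*(Z'_f+Y)$. Then $|g-g_*|_1\leq C\eta_1$ and
$\|g-g_*\|_{2,p}\leq CR$, so $\sigma_N(g,F_f)$ is defined for $\eta_1$ small and $N$ large. Define $Y^\sharp\in W^{4,p}\cap W_0^{2,p}$ by
\[
DD^*Y^\sharp=\big[\sigma_N(g,F_f)-F_f\big]-\big[\cF(Z'_f+Y)-\cF(Z'_f)-DD^*Y\big].
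\]
We estimate the first bracket by Proposition \ref{many}, and the second by integrating \eqref{weak} and \eqref{strong} along a segment.
With Lemma \ref{uc}, this gives
\begin{align*}
\|Y^\sharp\|_{4,p}\leq C(C_1+\eta_1R),&&\|Y^\sharp\|_3\leq o(1)+C\eta_1\tau.
\end{align*}
Here $C$ is independent of $\eta_1,R,\tau,N$, and $o(1)\to0$ uniformly as $N\to\infty$. Taking $C\eta_1\leq\frac12$, $R\geq2CC_1$ and $N$ large,
we get $Y^\sharp\in\cK_2$. The map
\[
(f,Y)\longmapsto(\operatorname{pr}f^\sharp,\,Y^\sharp)
\]
is continuous on $\cK_1\times\cK_2$, because $\Theta$ and $\sigma_N$ are weakly continuous and $L^p\subset H^{-1}$ is compact. By the
Schauder--Tychonoff theorem it has a fixed point $(f,Y)$.

\emph{Step 3: the two solutions agree.} The identity $Y=Y^\sharp$ means that
\begin{equation}\label{final}
\Theta(g)=\sigma_N(g,F_f)\quad\text{on }\Omega.
\end{equation}
In particular \eqref{shell} holds. So $f^\sharp\in\cK_1$, and therefore $f=f^\sharp$. This says that
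\[
\cF(Z'_f+\psi Y)=F_f+f=\cF(Z_f).
\]
The sections $Z'_f+\psi Y$ and $Z_f$ have the same Dirichlet data, and their $C^3$ norms are $O(\eta_1)$. By \eqref{weak} and Lemma \ref{uc},
their difference $Z$ satisfies $\|Z\|_3\leq C\eta_1\|Z\|_3$. For $\eta_1$ small they are equal. Hence $g=g_f$ on $\{t_0\leq t\leq t_0+d\}$.

We may thus extend $g$ by $g_f$ over $\{t\leq t_0\}$, where $\Theta(g_f)=F_f+f=0$. The extended metric is smooth near $M$, induces $h$, has the
required second fundamental form, and satisfies \eqref{final} on all of $X$. Proposition \ref{many}(3) turns it into an anti-self-dual metric
of class $W^{2,p}$ on $X\#N\CPb$, unchanged near the boundary. Lemma \ref{reg} completes the proof.
\end{proof}

\section{Consequences}\label{conseq}

Every closed oriented $3$-manifold bounds a compact simply connected $4$-manifold. A conformal factor equal to $1$ on the boundary preserves both
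$h$ and the equation $W^+=0$, and it can add any multiple of $h$ to the second fundamental form. Theorem \ref{main} therefore gives:

\begin{corollary}\label{cor}
Every closed oriented Riemannian $3$-manifold, connected or not, is isometric to the boundary of a compact simply connected anti-self-dual manifold.
The boundary can be made strictly convex, or minimal.
\end{corollary}

In particular, any two closed oriented Riemannian $3$-manifolds are joined by an anti-self-dual cobordism. So every invariant of such cobordisms
is trivial. For locally conformally flat cobordisms, the eta invariant modulo integers is a non-trivial invariant \cite{mor}.

In general the boundary cannot be made umbilic. The next statement is a smooth, one-sided form of the uniqueness in \cite{leb82}.

\begin{proposition}\label{umb}
A connected anti-self-dual manifold whose boundary is non-empty, umbilic and locally conformally flat is itself locally conformally flat.
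\end{proposition}
\begin{proof}
Near a boundary point, a conformal change makes the boundary flat and totally geodesic. Then $g=\delta+O(t^2)$ in Gaussian coordinates. Suppose that
$g=\delta+t^k\gamma+O(t^{k+1})$ with $k\geq2$. The equation $W^+=0$ puts $\gamma$ in the kernel of the symbol at $dt$, so $\gamma=dt\odot w+u\delta$.
Pulling back by $x\mapsto x-t^{k+1}w^\sharp/(k+1)$ and multiplying by $1-t^ku$ removes this term. By Borel's lemma we may assume that $g-\delta$
vanishes to infinite order at $t=0$.

Extending $g$ by $\delta$ to $t<0$ gives a smooth anti-self-dual metric whose Weyl tensor vanishes on an open set. The conformal class is locally
real-analytic, by the proof of Lemma \ref{reg}. Hence the Weyl tensor vanishes everywhere.
\end{proof}

Take for example the round lens space $L(3,1)$, whose eta invariant is $\pm\frac29$ in the normalization of \cite{aps}, or any closed hyperbolic
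$3$-manifold with non-integral eta invariant \cite{lr}. By \cite{mor}, it bounds no compact oriented locally conformally flat manifold.
By Proposition \ref{umb}, it is not the umbilic boundary of a compact anti-self-dual manifold either. By Corollary \ref{cor}, it does bound a
compact anti-self-dual manifold with non-umbilic boundary.

Our proof gives no useful bound on $N$. We do not know whether the summands $\CPb$ are needed, for instance whether every metric on $S^3$ bounds an
anti-self-dual ball.

\end{document}
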